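\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}

\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\rmd}{\mathrm{d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Prescribed Gauss map at infinity]{Entire minimal graphs in the Heisenberg group \\ with prescribed Gauss map at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every orientation-preserving diffeomorphism from the disk or the complex plane onto the hyperbolic plane $\h^2$ is asymptotic to a harmonic diffeomorphism, hence to the Gauss map of an entire minimal graph in the Heisenberg group $\nil$. In particular, every homeomorphism of the circle, quasisymmetric or not, extends to a harmonic diffeomorphism of $\h^2$. We also obtain harmonic diffeomorphisms from $\C$ onto $\h^2$ with prescribed boundary values.
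\end{abstract}

\maketitle

\section{Introduction}

Entire minimal graphs in the Heisenberg group $\nil$ are described by harmonic maps. B.~Daniel discovered that the Gauss map of a nowhere vertical minimal surface in $\nil$ is a harmonic map into the hyperbolic plane $\h^2$, from which the surface can be recovered (\cite{daniel}). He asked for a classification of entire minimal graphs by their Gauss maps. I.~Fern\'andez and P.~Mira classified them by the Hopf differential of this map (\cite{fm}), and Daniel and L.~Hauswirth showed that they are the only complete nowhere vertical examples (\cite{dh}). The growth of these graphs is studied in \cite{manzano}. The Hopf differential, however, does not readily tell how the Gauss map behaves at infinity, and one would like to know which behaviours occur.

Two aspects of this question have a long history. The first is the image of the map. Harmonic diffeomorphisms onto convex hulls of ideal sets were constructed in \cite{ct} and \cite{httw}, and carried over to $\nil$ in \cite[theorem 7.1]{daniel}. Later P.~Collin and H.~Rosenberg found a harmonic diffeomorphism from $\C$ onto the whole of $\h^2$, against a conjecture of R.~Schoen (\cite{cr}).

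The second aspect is the Dirichlet problem at infinity: extend a given homeomorphism of the circle to a harmonic diffeomorphism of $\h^2$. It was solved for sufficiently smooth diffeomorphisms by P.~Li and L.-F.~Tam and by K.~Akutagawa (\cite{lt1}, \cite{lt2}, \cite{lt3}, \cite{aku}), and for open sets of quasisymmetric maps in \cite{tw} and \cite{hw}. V.~Markovic then proved another conjecture of Schoen (\cite{schoen}) by solving it for all quasisymmetric maps (\cite{markovic}; see also \cite{bh}). These results rely on quantitative control of the boundary map. To our knowledge the problem has remained open for general homeomorphisms.

We prove that no such control is needed. Let $\Sigma$ be the disk or the complex plane. Then \emph{every} orientation-preserving diffeomorphism from $\Sigma$ onto $\h^2$ is asymptotic to a harmonic diffeomorphism (theorem \ref{main}). Consequently, a continuous self-map of the circle is the boundary value of an orientation-preserving harmonic diffeomorphism of $\h^2$ if and only if it is monotone of degree one (corollary \ref{dirichlet}). For $\Sigma=\C$ we recover the theorem of Collin and Rosenberg, now with prescribed boundary values. In $\nil$ this means that the conformal boundary of an entire minimal graph can be matched in any monotone way with the circle of horizontal directions (corollary \ref{monotone}).

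The proof goes through the Hopf differential, whose properties are collected in section \ref{sectionhopf}. Thin strips attached to a domain carry the boundary values of a harmonic diffeomorphism to any desired place. A Hopf differential that is very large along the sides of the strips then lets us enlarge the domain with almost no change to the map, and injectivity controls the map between the strips. This step is carried out in section \ref{sectionextension} and iterated in section \ref{sectionproof}. Section \ref{sectionexamples} contains examples.

Throughout, $\h^2$ is the disk $\D=\{|z|<1\}$ with the metric $4|\rmd z|^2/(1-|z|^2)^2$, and $\s^1=\partial\D$. The symbols $|\cdot|$, $\dist$, $\diam$, $\Delta$ and the disks $B(a,\rho)$ always refer to the Euclidean metric of $\C$. ``At infinity'' means along every sequence that leaves all compact subsets of the domain.

\section{The Gauss map of entire graphs} \label{sectiongauss}

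As in \cite{daniel}, $\nil$ is $\R^3$ with the metric for which
$$E_1=\partial_{x_1}-\tfrac12x_2\,\partial_{x_3},\qquad E_2=\partial_{x_2}+\tfrac12x_1\,\partial_{x_3},\qquad E_3=\partial_{x_3}$$
is an orthonormal frame. Let $\Sigma\subset\C$ be a simply connected domain and $X:\Sigma\to\nil$ a conformal immersion whose unit normal $N_1E_1+N_2E_2+\nu E_3$ satisfies $\nu>0$. We write $F=x_1+ix_2$ for its horizontal projection, which preserves orientation. The Gauss map $g:\Sigma\to\h^2$ is defined by
$$N_1+iN_2=\frac{2g}{1+|g|^2}.$$

To a map $g:\Sigma\to\h^2$ such that $g_z$ never vanishes we associate the functions $w$, $q$ and $\mu$ given by
$$e^w=\frac{2|g_z|}{1-|g|^2},\qquad q=\frac{4g_z\overline{g_{\bar z}}}{(1-|g|^2)^2},\qquad \mu=\frac{|g_{\bar z}|}{|g_z|}=|q|e^{-2w}.$$
Thus $q\,\rmd z^2$ is the Hopf differential of $g$, and the hyperbolic length element pulled back by $g$ satisfies
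\begin{equation} \label{pullback}
(1-\mu)e^w|\rmd z|\leqslant\frac{2|\rmd g|}{1-|g|^2}\leqslant(1+\mu)e^w|\rmd z|.
\end{equation}

We use the following known results.
\begin{itemize}
\item The Gauss maps of the minimal immersions $X$ as above are exactly the harmonic maps into $\h^2$ with $g_z\neq0$ everywhere. The induced length element is $2\frac{1+|g|^2}{1-|g|^2}e^w|\rmd z|$ (\cite[sections 3 and 4]{daniel}).
\item If such a minimal immersion is complete, then it is an entire graph, i.e., $F:\Sigma\to\C$ is a diffeomorphism (\cite[theorem 3.1]{dh}).
\item For an entire minimal graph, $e^w|\rmd z|$ is complete (\cite{fm}, which relies on \cite{cy}).
\end{itemize}

\begin{prop} \label{direction}
An orientation-preserving harmonic diffeomorphism $g:\Sigma\to\h^2$ is the Gauss map of an entire minimal graph, and $g-iF/|F|\to0$ at infinity.
\end{prop}

\begin{proof}
Since $\mu<1$, \eqref{pullback} shows that $e^w|\rmd z|$ is complete. Hence the minimal surface is complete, and it is an entire graph $x_3=u(x_1,x_2)$. We have
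$$N_1=-\nu\left(u_{x_1}+\tfrac12x_2\right),\qquad N_2=-\nu\left(u_{x_2}-\tfrac12x_1\right),$$
and minimality reads $\partial_{x_1}N_1+\partial_{x_2}N_2=0$. So $N_1+iN_2=i\nabla p$ for a function $p$ on $\R^2=\C$, and
$$\dive\frac{\nabla p}{\sqrt{1-|\nabla p|^2}}=\partial_{x_1}\frac{N_2}\nu-\partial_{x_2}\frac{N_1}\nu=1.$$
The map $\nabla p$ is an orientation-preserving diffeomorphism onto $\D$. Hence the Hessian of $p$ is definite, and by the last equation $p$ is convex.

Suppose that $x\to\infty$ along a sequence, with $x/|x|\to e$ and $\nabla p(x)\to\zeta\in\overline\D$. For each $y$, the inequality $\langle\nabla p(x)-\nabla p(y),x-y\rangle\geqslant0$ gives $\langle\zeta-\nabla p(y),e\rangle\geqslant0$. As $\nabla p(y)$ is an arbitrary point of $\D$, we get $\zeta=e$. It remains to note that $g-(N_1+iN_2)\to0$ at infinity, because $|g|\to1$.
\end{proof}

\section{Entire graphs with prescribed Gauss map at infinity} \label{sectionmain}

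\begin{thm} \label{main}
Let $\Sigma$ be $\D$ or $\C$, and let $f:\Sigma\to\h^2$ be an orientation-preserving diffeomorphism. Then there exists an orientation-preserving harmonic diffeomorphism $g:\Sigma\to\h^2$ such that $g-f\to0$ at infinity.

Moreover, either one of the following properties can be imposed.

1. Given $r\in(0,1)$ and a continuous function $\varepsilon:\Sigma\to(0,+\infty)$, we have
$$\left|g-\frac f{|f|}\right|<\varepsilon\quad\text{on }\{|f|\geqslant r\}.$$

2. Given a compact set $K\subset\Sigma$, a number $\kappa>0$ and the Gauss map $g_*:\Sigma\to\h^2$ of any entire minimal graph, we have $|g-g_*|<\kappa$ on $K$.
\end{thm}

We call a function $\psi:\R\to\R$ \emph{monotone of degree one} if it is non-decreasing and $\psi(t+2\pi)=\psi(t)+2\pi$ for all $t$. We use the same words for the map $e^{it}\mapsto e^{i\psi(t)}$.

\begin{cor} \label{monotone}
Let $\psi$ be monotone of degree one, not necessarily continuous. Then there is an entire minimal graph in $\nil$, conformally parametrized by $\D$, whose Gauss map $g$ is a diffeomorphism onto $\h^2$ and such that
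$$g(z)\to e^{i\psi(t)}\quad\text{and}\quad\frac{F(z)}{|F(z)|}\to-ie^{i\psi(t)}\quad\text{as }z\to e^{it},$$
for every point $t$ at which $\psi$ is continuous. There is also such a graph conformally parametrized by $\C$, the limits being taken as $|z|\to\infty$ and $z/|z|\to e^{it}$.
\end{cor}

\begin{cor} \label{dirichlet}
A continuous map $\varphi:\s^1\to\s^1$ is the boundary value of an orientation-preserving harmonic diffeomorphism of $\h^2$ if and only if it is monotone of degree one. In particular, every homeomorphism of $\s^1$ extends to a homeomorphism of $\overline\D$ that is a harmonic diffeomorphism of $\h^2$.
\end{cor}

\begin{proof}[Proof of corollary \ref{monotone}]
For $r\in[0,1)$, let $\psi_r$ be the convolution of $\psi$ with a standard mollifier supported in $[r-1,1-r]$. Let $a:[0,1)\to[0,1)$ be smooth, with $a=0$ on $[0,\frac12]$ and $a(r)\to1$ as $r\to1$. Set
$$f(re^{it})=r\exp\big(i(1-a(r))t+ia(r)\psi_r(t)\big).$$
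The argument of $f$ has positive derivative in $t$, and $f$ is the identity near $0$. So $f$ is an orientation-preserving diffeomorphism of $\D$. It tends to $e^{i\psi(t)}$ at $e^{it}$ whenever $\psi$ is continuous at $t$. We apply theorem \ref{main} and proposition \ref{direction} to $f$ if $\Sigma=\D$, and to $z\mapsto f(z/\sqrt{1+|z|^2})$ if $\Sigma=\C$.
\end{proof}

\begin{proof}[Proof of corollary \ref{dirichlet}]
The condition is sufficient by corollary \ref{monotone}. Conversely, suppose that $\varphi$ is the boundary value of an orientation-preserving diffeomorphism $g$ of $\D$. Then $\varphi$ has degree one. Three radii are mapped by $g$ to three arcs that leave $g(0)$ in the same cyclic order and meet nowhere else in $\D$. Hence $\varphi$ never reverses the cyclic order of three points with distinct images, so its lift to $\R$ is non-decreasing. Orientation-reversing homeomorphisms are handled by complex conjugation.
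\end{proof}

\begin{rem}
Every orientation-preserving harmonic diffeomorphism $\Sigma\to\h^2$ is allowed as $g_*$ in theorem \ref{main}. Hence, for any fixed $\varphi$, the solutions of the Dirichlet problem are dense among all orientation-preserving harmonic diffeomorphisms of $\h^2$, for uniform convergence on compact sets. That uniqueness can fail was known from the maps $x+iy\mapsto x+i\sinh(cy)/c$ of the upper half-plane (\cite{lt2}).
\end{rem}

\section{The Hopf differential} \label{sectionhopf}

This section contains the facts that we need about the Bochner equation. They are essentially due to T.~Wan (\cite{wan}); we include the short proofs for bounded data.

If $g$ is harmonic and $g_z$ never vanishes, then $q$ is holomorphic and
\begin{equation} \label{bochner}
\Delta w=e^{2w}-|q|^2e^{-2w}.
\end{equation}
Conversely, let $q$ be holomorphic and let $w$ solve \eqref{bochner} on a simply connected domain containing a base point $z_0$. Put $\sigma=w_z\rmd z-w_{\bar z}\rmd\bar z$ and $\omega=e^w\rmd z+\bar qe^{-w}\rmd\bar z$. The linear system
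$$\rmd\Phi=\frac12\,\Phi\begin{pmatrix}\sigma&\omega\\ \bar\omega&-\sigma\end{pmatrix},\qquad\Phi(z_0)=\mathrm{Id},$$
is integrable, and $\Phi$ takes values in $\mathrm{SU}(1,1)$. The map $g=\Phi_{12}/\Phi_{22}$ is the only harmonic map with data $(w,q)$ that is \emph{normalized}, meaning that $g(z_0)=0$ and $g_z(z_0)>0$. In particular, if the data converge smoothly on compact sets, then so do the normalized maps.

The right-hand side of \eqref{bochner} increases with $w$. This gives the \emph{comparison principle}: on a bounded open set, a subsolution $w_1$ and a supersolution $w_2$ with $\limsup(w_1-w_2)\leqslant0$ at the boundary satisfy $w_1\leqslant w_2$. Next, away from the zeros of $q$ we have
\begin{equation} \label{eqmu}
\Delta\log\mu=2e^{2w}(\mu^2-1)\geqslant4e^{2w}\log\mu.
\end{equation}
By the strong maximum principle, if $\mu\leqslant1$ on a domain, then either $\mu<1$ everywhere or $\mu\equiv1$.

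For a bounded simply connected domain $\Omega$, let $e^{v_\Omega}|\rmd z|$ be its complete metric of curvature $-1$. Then $\Delta v_\Omega=e^{2v_\Omega}$, so $v_\Omega$ is a subsolution of \eqref{bochner} for every $q$. We recall two classical facts (\cite[chapter 1]{pommerenke}). By Koebe's theorem,
\begin{equation} \label{koebe}
e^{-v_\Omega(z)}\leqslant2\dist(z,\partial\Omega).
\end{equation}
By Carath\'eodory's kernel theorem, if $(\Omega_k)$ is a decreasing sequence of such domains and $\Omega$ is a component of the interior of $\bigcap\Omega_k$, then $v_{\Omega_k}\to v_\Omega$ locally uniformly on $\Omega$.

\begin{prop} \label{wan}
Let $\Omega\ni z_0$ be a bounded simply connected domain and $q$ a bounded holomorphic function on $\Omega$. Set $M=\sup_\Omega|q|e^{-2v_\Omega}$.

1. Every solution of \eqref{bochner} on $\Omega$ satisfies $w\leqslant v_\Omega+\frac12\log(1+M)$.

2. Exactly one solution satisfies $w\geqslant v_\Omega$. We denote it by $w[\Omega,q]$, and its normalized harmonic map by $g[\Omega,q]$.

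3. For this solution $|q|<e^{2w}$, and $g[\Omega,q]$ is an orientation-preserving diffeomorphism onto $\h^2$. If $\Omega$ is a Jordan domain, then $g[\Omega,q]$ extends to a homeomorphism from $\overline\Omega$ onto $\overline\D$.
\end{prop}

\begin{proof}
1. Let $c=\frac12\log(1+M)$. Exhaust $\Omega$ by smooth Jordan domains $\Omega'$ with $\overline{\Omega'}\subset\Omega$. Since $v_{\Omega'}\geqslant v_\Omega$ and $1+M-\frac{M^2}{1+M}\geqslant1$, the function $v_{\Omega'}+c$ is a supersolution on $\Omega'$. It tends to $+\infty$ at $\partial\Omega'$, so $w\leqslant v_{\Omega'}+c$. We let $\Omega'$ tend to $\Omega$.

2. In the same way $v_\Omega+c$ is a supersolution. So there is a solution between $v_\Omega$ and $v_\Omega+c$ on each $\Omega'$, and by interior estimates a subsequence of these converges to a solution on $\Omega$.

Let $w_1,w_2\geqslant v_\Omega$ be two solutions. Their difference $d=w_1-w_2$ is bounded by 1., and $\Delta d\geqslant2e^{2v_\Omega}d$ wherever $d>0$. Let $C$ be the hyperbolic cosine of the distance to $z_0$ in the metric $e^{v_\Omega}|\rmd z|$; it satisfies $\Delta C=2e^{2v_\Omega}C$. For $s>0$, the function $d-sC$ tends to $-\infty$ at infinity and cannot have a positive maximum. Hence $d\leqslant0$, and $d=0$ by symmetry.

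3. By \eqref{koebe}, $\mu$ tends to $0$ at $\partial\Omega$. By \eqref{eqmu} it has no maximum larger than $1$, so $\mu\leqslant1$, and then $\sup\mu<1$. By \eqref{pullback}, $g[\Omega,q]$ is a local isometry for a complete metric on $\Omega$, hence a diffeomorphism onto $\h^2$. It is quasiconformal, and a quasiconformal map between Jordan domains extends to a homeomorphism of their closures (\cite[section I.8]{lv}).
\end{proof}

\begin{lemma} \label{convergence}
Let $\Omega$ and $q$ be as in proposition \ref{wan}. Let $(w_k,q_k)$ be solutions of \eqref{bochner} on $\Omega$. Assume that $q_k\to q$ and that $w_k\geqslant v_k$, where $v_k\to v_\Omega$, both limits being locally uniform. Then $w_k\to w[\Omega,q]$ and the normalized maps converge to $g[\Omega,q]$, smoothly on compact sets.
\end{lemma}

\begin{proof}
Part 1 of proposition \ref{wan}, applied on small disks, bounds the $w_k$ locally from above. They are locally bounded from below by hypothesis. By interior estimates, every subsequence has a further subsequence converging smoothly on compact sets to a solution $w\geqslant v_\Omega$. By part 2 this limit is $w[\Omega,q]$.
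\end{proof}

\section{Extension along arcs} \label{sectionextension}

Let $\Sigma$ and $f$ be as in theorem \ref{main}, and fix $z_0\in\Sigma$. We use $f$ to put polar coordinates on $\Sigma$: the pair $(r,\theta)$ stands for the point $f^{-1}(re^{i\theta})$. The sets $U_r=\{|f|<r\}$, $0<r<1$, are smooth Jordan domains with closure in $\Sigma$.

Suppose that $z_0\in U_r$, and let $g=g[U_r,q]$ for a polynomial $q$. On $\partial U_r$ we can write $g(r,\theta)=e^{i\psi(\theta)}$, where $\psi$ is an increasing homeomorphism of $\R$ with $\psi(\theta+2\pi)=\psi(\theta)+2\pi$. We define the \emph{defect} of $g$ by
$$d(g)=\max_\theta|\psi(\theta)-\theta|,$$
where the lift $\psi$ is chosen to make this number as small as possible.

\begin{prop} \label{extension}
Let $0<r_0<r_1<1$, $U=U_{r_0}$ and $U'=U_{r_1}$, with $z_0\in U$. Let $K_0\subset U$ be compact and $0<\eta<\frac14$. For every polynomial $q$ there is a polynomial $q'$ such that $g=g[U,q]$ and $g'=g[U',q']$ satisfy
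\begin{enumerate}
\item[1.] $|q'-q|\leqslant\eta$ on $\overline U$, and $|w[U',q']-w[U,q]|\leqslant\eta$ on $K_0$;
\item[2.] $|g'-g|\leqslant5\eta$ on $\overline U$;
\item[3.] $\big|g'-f/|f|\big|\leqslant d(g)+4\eta$ on $\overline{U'}\setminus U$;
\item[4.] $d(g')\leqslant7\eta$.
\end{enumerate}
\end{prop}

The proof uses two lemmas about crosscuts. A crosscut of a Jordan domain $\Omega$ is a simple arc in $\Omega$ joining two distinct points of $\partial\Omega$; it divides $\Omega$ into two components. If it avoids $z_0$, we say that it \emph{cuts off} the closure of the component that does not contain $z_0$. In both lemmas, $\Omega\ni z_0$ is a Jordan domain, $q$ is a polynomial and $g=g[\Omega,q]$.

\begin{lemma} \label{crosscut}
Let $\Lambda$ be a crosscut of $\Omega$ that cuts off $P$. If $g(\Lambda)\subset\overline{B(\xi,\ell)}$ with $\xi\in\s^1$ and $\ell<1$, then $g(P)\subset\overline{B(\xi,\ell)}$.
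\end{lemma}

\begin{proof}
The set $\D\setminus\overline{B(\xi,\ell)}$ is connected, contains $g(z_0)=0$ and does not meet $g(\Lambda)$. Hence its preimage lies in the component of $\Omega\setminus\Lambda$ that contains $z_0$.
\end{proof}

The second lemma is the classical length--area argument.

\begin{lemma} \label{lengtharea}
Let $G\subset\Omega$ be open, $a\in\C$, $0<\rho<1$ and $S\subset\overline\Omega$. Assume that, for every $t\in[\rho,\sqrt\rho]$, the set $\Lambda_t=G\cap\partial B(a,t)$ is a crosscut of $\Omega$ that cuts off a set containing $S$, and that $|q|\leqslant\frac1{32\rho}$ on $\Lambda_t$. Then
$$\diam g(S)\leqslant\frac{22}{\sqrt{\log(1/\rho)}}.$$
\end{lemma}

\begin{proof}
Every point of $\Lambda_t$ is within distance $2\sqrt\rho$ of $\partial\Omega$. By \eqref{koebe}, on $\Lambda_t$ we have $\mu\leqslant|q|e^{-2v_\Omega}\leqslant16\rho|q|\leqslant\frac12$, and so
$$(|g_z|+|g_{\bar z}|)^2\leqslant3(|g_z|^2-|g_{\bar z}|^2).$$
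Let $\ell(t)$ be the Euclidean length of $g(\Lambda_t)$. Since $g$ is injective with values in $\D$, the Cauchy--Schwarz inequality gives
$$\int_\rho^{\sqrt\rho}\frac{\ell(t)^2}t\,\rmd t\leqslant2\pi\cdot3\cdot\mathrm{Area}(\D)=6\pi^2.$$
So $\ell(t)\leqslant11/\sqrt{\log(1/\rho)}$ for some $t$. The arc $g(\Lambda_t)$ lies in the closed disk of radius $\ell(t)$ about one of its endpoints, which is on $\s^1$. Hence $\diam g(S)\leqslant2\ell(t)$, by lemma \ref{crosscut} if $\ell(t)<1$ and trivially otherwise.
\end{proof}

\begin{proof}[Proof of proposition \ref{extension}]
\emph{Step 1: the arcs.} Let $\psi$ be a lift of the boundary values of $g$ that realizes $d(g)$. Choose numbers
$$\beta_1<\dots<\beta_m<\beta_{m+1}=\beta_1+2\pi,\qquad\beta_{j+1}-\beta_j\leqslant\eta,$$
and set $\xi_j=e^{i\beta_j}$. Let $\theta_j$ be the affine function with
$$\theta_j(r_0)=\psi^{-1}(\beta_j),\qquad\theta_j(r_1)=\beta_j.$$
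On $[r_0,r_1]$ we have $\theta_j<\theta_{j+1}$, $\theta_{m+1}=\theta_1+2\pi$ and $|\theta_j-\beta_j|\leqslant d(g)$. The arcs
$$\gamma_j=\{(r,\theta_j(r));\ r_0\leqslant r\leqslant r_1\},\qquad1\leqslant j\leqslant m,$$
are therefore disjoint. The arc $\gamma_j$ joins a point $a_j\in\partial U$ with $g(a_j)=\xi_j$ to a point $b_j\in\partial U'$ with $f(b_j)/|f(b_j)|=\xi_j$.

Let $\tau_j$ be the preimage under $g$ of the segment $[0,\xi_j]$; it meets $\partial U$ only at $a_j$. Set
$$K=\{|g|\leqslant1-\eta\},\qquad E=K\cup\bigcup_j(\tau_j\cup\gamma_j).$$
Let $\hat g$ be the continuous function on $E$ that equals $g$ on $E\cap\overline U$ and $\xi_j$ on $\gamma_j$. In steps 2 and 3 we find $q'$ satisfying property 1 and
\begin{equation} \label{skeleton}
|g'-\hat g|\leqslant\eta\quad\text{on }E.
\end{equation}

\emph{Step 2: attaching thin strips.} For small $\delta>0$, the strips
$$T_j=\{(r,\theta);\ r_0\leqslant r<r_1,\ |\theta-\theta_j(r)|<\delta\}$$
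have disjoint closures, and $\Omega_\delta=U\cup\bigcup_jT_j$ is a Jordan domain. Let $g_\delta=g[\Omega_\delta,q]$. As $\delta$ decreases to $0$, the domains $\Omega_\delta$ decrease, and the interior of their intersection is $U$. By the kernel theorem and lemma \ref{convergence}, $w[\Omega_\delta,q]\to w[U,q]$ and $g_\delta\to g$ locally uniformly on $U$.

We claim that $g_\delta\to\hat g$ uniformly on $E$. Fix $\rho>0$ so small that $|q|\leqslant\frac1{32\rho}$ on $\overline{U'}$, that the disks $\overline{B(a_j,\sqrt\rho)}$ are disjoint and avoid $z_0$, and that $U\cap\partial B(a_j,t)$ is a single arc for all $t\leqslant\sqrt\rho$. For small $\delta$, each strip $T_j$ meets $\partial U$ only inside $B(a_j,\rho)$. Then, for $t\in[\rho,\sqrt\rho]$, the arc $U\cap\partial B(a_j,t)$ is a crosscut of $\Omega_\delta$, and it cuts off a set containing
$$S_j=\big(\overline U\cap B(a_j,\rho)\big)\cup\gamma_j.$$
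Lemma \ref{lengtharea} with $G=U$ gives $\diam g_\delta(S_j)\leqslant22/\sqrt{\log(1/\rho)}$. Now $E\setminus\bigcup S_j$ is relatively compact in $U$, and each $E\cap S_j$ contains points of $U$. Hence
$$\limsup_{\delta\to0}\ \max_E|g_\delta-\hat g|\leqslant\frac{22}{\sqrt{\log(1/\rho)}}+\max_j\diam\hat g(E\cap S_j).$$
The right-hand side tends to $0$ with $\rho$, which proves the claim.

From now on we fix $\delta$ such that $|g_\delta-\hat g|\leqslant\eta/2$ on $E$ and $|w[\Omega_\delta,q]-w[U,q]|\leqslant\eta/2$ on $K_0$. We write $\Omega=\Omega_\delta$.

\emph{Step 3: filling the gaps between the strips.} For small $s>0$, consider the Jordan domain
$$V_s=U_{r_0+s}\cup\bigcup_j\{(r,\theta);\ r_0\leqslant r<r_1+s,\ |\theta-\theta_j(r)|<\delta+s\}.$$
We have $\overline\Omega\subset V_s$, $\overline{V_s}\subset V_{2s}$ and $\bigcap_sV_s=\overline\Omega$. The set $A_s=\partial V_s\cap\overline{U'}$ consists of $m$ disjoint simple arcs, one between each pair of consecutive strips, and it does not meet $\overline\Omega$. So the compact set $\overline\Omega\cup A_s$ has connected complement in $\C$. By Runge's theorem there is a polynomial $q_s$ with
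$$|q_s-q|<s\quad\text{on }\overline\Omega,\qquad|q_s|>\exp(2v_{V_{2s}})\quad\text{on }A_s.$$

Let $w_s=w[U',q_s]$. The boundary of $V_s\cap U'$ is contained in $A_s\cup\partial U'$. On $A_s\cap U'$ we have $e^{2w_s}>|q_s|$ by proposition \ref{wan}, so $w_s>v_{V_{2s}}$ there. At $\partial U'$ the function $w_s$ tends to $+\infty$, whereas $v_{V_{2s}}$ is bounded on $\overline{V_s}$. By the comparison principle,
$$w_s\geqslant v_{V_{2s}}\quad\text{on }V_s\cap U'\supset\Omega.$$
By the kernel theorem and lemma \ref{convergence}, $w_s\to w[\Omega,q]$ and $g[U',q_s]\to g_\delta$ locally uniformly on $\Omega$ as $s\to0$.

We claim that the last convergence is uniform on $E$. Note that $E\subset\Omega\cup\{b_1,\dots,b_m\}$, and that $\Omega$ coincides with $U'$ near each $b_j$. Fix $\rho>0$ so small that $|q|+1\leqslant\frac1{32\rho}$ on $\overline\Omega$ and that, for all $t\leqslant\sqrt\rho$, the set $U'\cap\partial B(b_j,t)$ is a single arc contained in $T_j$. Since $|q_s|\leqslant|q|+1$ on these arcs, lemma \ref{lengtharea} applies to $g[U',q_s]$, with $G=U'$. It shows that the image of $\overline{U'}\cap B(b_j,\rho)$ has diameter at most $22/\sqrt{\log(1/\rho)}$, for all small $s$. As in step 2 we get
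$$\limsup_{s\to0}\ \max_E\big|g[U',q_s]-g_\delta\big|\leqslant\frac{22}{\sqrt{\log(1/\rho)}}+\max_j\diam g_\delta\big(E\cap B(b_j,\rho)\big).$$
The right-hand side tends to $0$ with $\rho$, because $g_\delta$ is continuous on $\overline\Omega$. This proves the claim.

Taking $q'=q_s$ with $s$ small enough, we obtain property 1 and \eqref{skeleton}.

\emph{Step 4: estimates between the arcs.} Let $P_j$ be the union of the two sets
$$P_j^-=g^{-1}\big(\{te^{i\beta};\ 1-\eta\leqslant t\leqslant1,\ \beta_j\leqslant\beta\leqslant\beta_{j+1}\}\big),$$
$$P_j^+=\{(r,\theta);\ r_0\leqslant r\leqslant r_1,\ \theta_j(r)\leqslant\theta\leqslant\theta_{j+1}(r)\}.$$
The sets $K,P_1,\dots,P_m$ cover $\overline{U'}$. The set $P_j$ is cut off by a crosscut $\Lambda_j\subset E$ of $U'$. This crosscut runs from $b_j$ along $\gamma_j$ and $\tau_j$ to $\partial K$, follows $\partial K$, and returns along $\tau_{j+1}$ and $\gamma_{j+1}$ to $b_{j+1}$ (indices modulo $m$).

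We have $|g-\xi_j|\leqslant2\eta$ on $P_j^-$ and $|\hat g-\xi_j|\leqslant2\eta$ on $\Lambda_j$. By \eqref{skeleton} and lemma \ref{crosscut},
\begin{equation} \label{sector}
|g'-\xi_j|\leqslant3\eta\quad\text{on }P_j.
\end{equation}
Thus $|g'-g|\leqslant5\eta$ on $P_j^-$. Together with \eqref{skeleton} on $K$, this is property 2. At a point $(r,\theta)\in P_j^+$ we have $|\theta-\beta_j|\leqslant d(g)+\eta$, so \eqref{sector} gives property 3. If moreover $r=r_1$, then $\beta_j\leqslant\theta\leqslant\beta_{j+1}$, and so $|g'-e^{i\theta}|\leqslant4\eta<1$. Hence $d(g')\leqslant\frac\pi2\cdot4\eta\leqslant7\eta$, which is property 4.
\end{proof}

\begin{rem}
Step 2 is modelled on the exposing of boundary points by F.~Forstneri\v c and E.~F.~Wold (\cite{fw}). The use of Runge's theorem to make a metric large along prescribed sets, as in step 3, goes back to L.~Jorge and F.~Xavier (\cite{jx}). Runge's theorem gives no information about $q'$ in the gaps between the strips, and none is needed: estimate \eqref{sector} holds there because $g'$ is injective.
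\end{rem}

\section{Proof of the theorem} \label{sectionproof}

\begin{proof}[Proof of theorem \ref{main}]
\emph{The construction.} Let $0<r_0<r_1<\dots$ be a sequence tending to $1$, with $z_0\in U_{r_0}$, and write $W_n=U_{r_n}$. Let $q_0$ be any polynomial. Let $\varepsilon$ be a positive continuous function on $\Sigma$; we may assume that $\varepsilon\leqslant1-|f|$. Choose numbers $\eta_n\in(0,\frac14)$ such that
$$7\sum_{k\geqslant n-1}\eta_k<\min_{\overline{W_{n+1}}}\varepsilon\qquad\text{for all }n\geqslant1.$$
We define polynomials $q_n$ inductively. Given $q_n$, let $q_{n+1}$ be provided by proposition \ref{extension} with $U=W_n$, $U'=W_{n+1}$, $\eta=\eta_n$ and $K_0=\overline{W_{n-1}}$ ($K_0=\emptyset$ if $n=0$). Set $w_n=w[W_n,q_n]$ and $g_n=g[W_n,q_n]$.

By property 1, $q_n$ and $w_n$ converge locally uniformly on $\Sigma$ to functions $q$ and $w$. By interior estimates the convergence is smooth on compact sets. So $q$ is holomorphic, $w$ solves \eqref{bochner}, and $g_n$ converges to the normalized harmonic map $g:\Sigma\to\h^2$ with data $(w,q)$.

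Let $n\geqslant1$. On $\overline{W_{n+1}}\setminus W_n$, properties 2, 3 and 4 give
$$\left|g-\frac f{|f|}\right|\leqslant d(g_n)+4\eta_n+5\sum_{k>n}\eta_k\leqslant7\sum_{k\geqslant n-1}\eta_k<\varepsilon.$$
Thus $\big|g-f/|f|\big|<\varepsilon$ on $\Sigma\setminus W_1$. In particular $|g-f|<2(1-|f|)$ there, so $g-f\to0$ at infinity and $g$ is proper. By property 2 we also have
\begin{equation} \label{start}
|g-g_0|\leqslant5\sum_{k\geqslant0}\eta_k\quad\text{on }\overline{W_0}.
\end{equation}

Since $|q_n|<e^{2w_n}$, the limit satisfies $\mu\leqslant1$. If $\mu\equiv1$, then the Jacobian of $g$ vanishes identically, and $g(\Sigma)$ has measure zero. But $g|_{\partial W_1}$ winds once around $0$, so $g(W_1)$ contains a neighbourhood of $0$. Hence $\mu<1$ everywhere. Therefore $g$ is a proper orientation-preserving local diffeomorphism into $\h^2$, and so it is a diffeomorphism onto $\h^2$.

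Taking $z_0=f^{-1}(0)$ and $r_1=r$, we obtain the theorem with property 1.

\emph{Approximation.} Let $K$, $\kappa$ and $g_*$ be as in property 2 of the theorem. Orientation-preserving isometries of $\h^2$ are bi-Lipschitz maps of $\overline\D$. So, after composing both $f$ and $g_*$ with such an isometry, we may assume that $g_*$ is normalized at $z_0$. Let $(w_*,q_*)$ be its data; the metric $e^{w_*}|\rmd z|$ is complete.

By the comparison principle, the functions $w[U_r,q_*]$ decrease as $r$ increases and stay above $w_*$. As $r\to1$ they converge, smoothly on compact sets, to a solution of \eqref{bochner} on $\Sigma$ that is at least $w_*$, and so also defines a complete metric. For a given $q_*$ on $\D$ or $\C$ there is at most one solution with this property (\cite{wan}, \cite{wanau}). Hence the limit is $w_*$, and $g[U_r,q_*]\to g_*$ locally uniformly.

Choose $r_0$ such that $K\cup\{z_0\}\subset U_{r_0}$ and $|g[U_{r_0},q_*]-g_*|<\kappa/3$ on $K$. By Runge's theorem and lemma \ref{convergence}, there is a polynomial $q_0$ such that $|g[U_{r_0},q_0]-g[U_{r_0},q_*]|<\kappa/3$ on $K$. We run the construction from $r_0$ and $q_0$, with $5\sum\eta_k<\kappa/3$. By \eqref{start}, $|g-g_*|<\kappa$ on $K$.
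\end{proof}

\section{Examples} \label{sectionexamples}

Each harmonic diffeomorphism below is the Gauss map of an entire minimal graph, by proposition \ref{direction}.

\begin{ex}[arbitrarily fast convergence]
Take $\Sigma=\D$ and $f(z)=z$. For every continuous function $\varepsilon:[\frac12,1)\to(0,+\infty)$, there is a harmonic diffeomorphism $g$ of $\h^2$ with
$$|g(re^{it})-e^{it}|<\varepsilon(r)\qquad\text{for }\tfrac12\leqslant r<1.$$
With $f(z)=z/\sqrt{1+|z|^2}$ we get the same statement on $\C$, for $\frac12\leqslant r<+\infty$.
\end{ex}

\begin{ex}[constant boundary values]
Take $\psi(t)=2\pi\lfloor t/2\pi\rfloor$ in corollary \ref{monotone}. We obtain a harmonic diffeomorphism from $\D$ onto $\h^2$ that tends to the single ideal point $1$ at every point of $\s^1\setminus\{1\}$.
\end{ex}

\begin{ex}[no radial limits]
Take $f(z)=z\exp\big(i/(1-|z|^2)\big)$. Along every radius of $\D$, the resulting harmonic diffeomorphism accumulates at every point of $\s^1$. So there is no Fatou theorem for harmonic diffeomorphisms of $\h^2$.
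\end{ex}

\begin{ex}[prescribed harmonic measure]
Let $\lambda$ be any Borel probability measure on $\s^1$. Using the quantile function of $\lambda$, choose $\psi$ monotone of degree one such that $t\mapsto-ie^{i\psi(t)}$ pushes the uniform probability on $[0,2\pi)$ forward to $\lambda$. The function $\psi$ has at most countably many discontinuities. Consider the graph $X:\D\to\nil$ given by corollary \ref{monotone}. By conformal invariance, Brownian motion on this graph, started at $X(0)$, almost surely has a limiting horizontal direction $\lim F/|F|$, and this direction has law $\lambda$.
\end{ex}

\section{Final remark}

We point out three things that are not proved here.
\begin{itemize}
\item Our maps need not be quasiconformal, even when the boundary map is quasisymmetric. So corollary \ref{dirichlet} does not give a new proof of Markovic's theorem, which provides a quasiconformal extension.
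\item We only treat Gauss maps onto the whole of $\h^2$. We do not know which boundary correspondences occur when the image is the convex hull of a proper closed subset of $\s^1$. Injectivity is essential in our proof, so we also say nothing about boundary maps that are not monotone.
\item The results concern entire graphs only. They do not decide whether every complete stable minimal surface in $\nil$ is an entire graph or a vertical plane (see \cite{mpr} and \cite{manzano} for partial results).
\end{itemize}

\end{document}
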